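# Completeness of GLP for the canonical topologies on the ordinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Japaridze's polymodal provability logic GLP can be complete for the canonical derived topologies on the ordinals. This answers a question of Beklemishev and Gabelaia. We first derive completeness from global square and the Full Reflection of Jech and Witzany. We then give a second proof in the constructible universe. In $L$, GLP is complete if and only if there is a $\Pi^1_n$-indescribable cardinal for every $n$. The second proof also covers the transfinite logics $\mathrm{GLP}_\Lambda$.

## 1. Introduction

Let $\tau_0$ be the interval topology on the ordinals. For $\xi>0$, let $\tau_\xi$ be generated by $\tau_0$ and all sets $d_\eta A$ with $\eta<\xi$, where $d_\eta A$ is the set of $\tau_\eta$-limit points of $A$. Thus $d_1A$ is the trace of $A$: the set of ordinals of uncountable cofinality in which $A$ is stationary.

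The logic $\mathrm{GLP}_\Lambda$ is the normal modal logic with modalities $[\xi]$ for $\xi<\Lambda$ and axioms
$$[\xi]([\xi]\varphi\to\varphi)\to[\xi]\varphi,\qquad [\eta]\varphi\to[\xi]\varphi,\qquad \langle\eta\rangle\varphi\to[\xi]\langle\eta\rangle\varphi\qquad(\eta<\xi).$$
GLP is $\mathrm{GLP}_\omega$. Interpret variables as subsets of an ordinal $\Theta$ and $\langle\xi\rangle$ as $d_\xi$. Let $\mathrm{Log}_\Lambda(\Theta)$ be the set of valid formulas. It always includes $\mathrm{GLP}_\Lambda$. The *ordinal completeness problem* asks whether $\mathrm{Log}_\omega(\Theta)=\mathrm{GLP}$ can hold, under suitable set-theoretic hypotheses [BG2, Ba].

### Previous results

* Abashidze and Blass proved that the unimodal logic GL is complete for $\tau_0$. Blass [Bl] proved completeness for $\tau_1$ from square principles. He also showed that it can fail, relative to a Mahlo cardinal.
* Beklemishev [Be2] proved that $\mathrm{GLP}_2$ is complete for $(\tau_0,\tau_1)$ in $L$.
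* Beklemishev and Gabelaia [BG1] proved GLP complete for other, non-canonical topologies. Fernández-Duque [FD] extended this to transfinite $\Lambda$.
* Bagaria [Ba], extending [Je, BMS], proved that in $L$ a regular cardinal is non-isolated in $\tau_{\xi+1}$ if and only if it is $\Pi^1_\xi$-indescribable ($\xi\ge1$).
* Golshani [Go] started from GCH and a measurable $\kappa$ with $o(\kappa)\ge\kappa$. Using Witzany's forcing, he obtained a model in which GL is complete for each single $\tau_n$, and $\mathrm{GLP}_2$ is complete for each pair $(\tau_{2k},\tau_{2k+1})$.

Related square principles are studied in [BW] and in the recent preprint [H], of which I have seen only an excerpt. They are not used here. I know of no earlier completeness theorem for three or more of the canonical topologies together.

### New results

Write $\square$ for Jensen's global square principle.

**Theorem A.** Assume $\square$. Suppose that $\theta$ is the least cardinal that is $\theta$-Mahlo, and that Full Reflection holds at every regular uncountable $\lambda<\theta$. Then $\mathrm{Log}_\omega(\Theta)=\mathrm{GLP}$ for all $\Theta\ge\theta$.

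Jech and Witzany [JW] proved that if GCH holds and $\kappa$ has a repeat point, then in a cofinality-preserving extension $\kappa$ is measurable and Full Reflection holds at all $\lambda\le\kappa$. Such extensions preserve $\square$, and a measurable $\kappa$ is $\kappa$-Mahlo. So GLP is complete in their model whenever the ground model satisfies $\square$, as the fine-structural models at this level do [SZ, Ze].

**Theorem B.** Assume $V=L$, or just $\square$ and the existence of a coherent enumeration (Definition 5.1). Let $\Lambda\ge3$ and $\Theta$ be ordinals. Then $\mathrm{Log}_\Lambda(\Theta)=\mathrm{GLP}_\Lambda$ if and only if
$$\Theta\cap d_\xi^{\,j}(\mathrm{On})\ne\emptyset\quad\text{for all }\xi<\Lambda\text{ and }j<\omega .$$

**Corollary C.** Assume $V=L$. Then GLP is complete for the canonical topologies if and only if there is a $\Pi^1_n$-indescribable cardinal for every $n$. If $\Lambda\geq 3$ and there is a $\Pi^1_\xi$-indescribable cardinal below $\Theta$ for each $0<\xi<\Lambda$, then $\mathrm{Log}_\Lambda(\Theta)=\mathrm{GLP}_\Lambda$.

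Provability is invariant under order-preserving renaming of modalities [BFJ]. So Corollary C includes Golshani's completeness statements, and obtains them in $L$ from indescribable cardinals.

### Method

The idea of [JW] is to make reflection among regular cardinals copy a prescribed well-founded pattern. At each $\lambda$, sets are made nonstationary along a list of length $\lambda^+$, and the lists at different cardinals cohere. Our first proof uses the outcome, Full Reflection, and the lists in our second resemble theirs.

Section 3 reduces completeness to realizing finite patterns on the regular cardinals. It builds on Blass's use of squares and on the ordinal products of [BG1]. Section 4 realizes the patterns using Full Reflection, through Golshani's transfer theorem. Section 5 realizes them using coherent lists in $L$, where the clubs are found rather than forced. The position of a club in the list behaves like the Gödel number of a proof. This lets us run Solovay's construction [So], in a form combining ideas from [dJJM] and [Be3].

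## 2. Preliminaries

$\mathrm{Reg}$ is the class of regular uncountable cardinals. Limit ordinals are nonzero. A function is *normal* if it is strictly increasing and continuous.

### Neighbourhood filters

Let $F^\xi_\alpha$ be the filter of all $X\subseteq\alpha$ such that $X\cup\{\alpha\}$ is a $\tau_\xi$-neighbourhood of $\alpha$. It may be improper. We have $\alpha\in d_\xi A$ if and only if $A$ meets every member of $F^\xi_\alpha$, and this depends only on $A\cap\alpha$. "For $\xi$-almost all $\beta<\alpha$" refers to $F^\xi_\alpha$. "Almost all" without an index refers to the club filter.

We use the following facts.

**(T1)** $F^0_\alpha$ is generated by the intervals $(\gamma,\alpha)$ with $\gamma<\alpha$. $F^1_\alpha$ is the club filter if $\operatorname{cf}\alpha>\omega$, and is improper otherwise. The filters increase with $\xi$, and at limit $\xi$ they are unions of the earlier ones.

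**(T2)** $d_\eta A$ is $\tau_\eta$-closed and $\tau_{\eta+1}$-open. Also $d_\eta A=d_\eta(A\setminus d_\eta A)$, since $\tau_\eta$ is scattered.

**(T3)** If $F^\zeta_\alpha$ is proper, then $F^{\zeta+1}_\alpha$ is generated by the sets $\alpha\cap d_\zeta X$ with $X\subseteq\alpha$ and $\alpha\in d_\zeta X$. Indeed, $\tau_\zeta$ has a base of closed sets, and a closed neighbourhood $U$ of $\alpha$ satisfies $\alpha\in d_\zeta(U\cap\alpha)\subseteq U$.

**(T4)** $F^{\alpha+1}_\alpha$ is improper. Indeed, by induction $\alpha\cap d_\alpha(\alpha)=\emptyset$, and this set belongs to $F_\alpha^{\alpha+1}$.

**Lemma 2.1.** Let $e:\gamma+1\to\mathrm{On}$ be normal, let $\beta\le\gamma$ be a limit, and let $\xi\ge1$. Then $e(\beta)\in d_\xi A$ if and only if $\beta\in d_\xi(e^{-1}A)$.

*Proof.* Use induction on $\xi$, for all $\beta$ at once. If $\operatorname{cf}\beta=\omega$, both sides are false. Otherwise $A\mapsto e^{-1}A$ induces an isomorphism from $\mathcal P(e(\beta))/\mathrm{NS}$ to $\mathcal P(\beta)/\mathrm{NS}$.

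Over the club filter, $F^\xi_{e(\beta)}$ is generated by the sets $e(\beta)\cap d_\eta A$ with $1\le\eta<\xi$ and $e(\beta)\in d_\eta A$. By induction, $e^{-1}(d_\eta A)$ and $d_\eta(e^{-1}A)$ contain the same limit ordinals $\le\beta$. So the isomorphism matches these generators with those of $F^\xi_\beta$. ∎

### Frames

A *frame* is a finite set $W$ with irreflexive relations $R_0,\dots,R_n$, where $n\ge1$, such that:

* if $xR_ly$ and $k<l$, then $R_k(x)=R_k(y)$;
* if $xR_ky$, $yR_lz$ and $k\le l$, then $xR_kz$.

Here $R_k(x)=\{y:xR_ky\}$. Put $R_k^*=\bigcup_{l\ge k}R_l$, which is empty if $k>n$. This is a strict partial order, because $xR_kyR_lz$ implies $xR_{\min(k,l)}z$. Let $\sim_k$ be the equivalence relation generated by $R^*_{k+1}$, and put
$$N_k(x)=\bigcup\{R_k^*(y):y\sim_kx\}.$$
If $x\sim_ky$, then $R_k(x)=R_k(y)$ and $N_k(x)=N_k(y)$.

Fix indices $\xi_0<\dots<\xi_n$ with $\xi_0=0$ and $\xi_1=1$. A partial map $f$ from ordinals to $W$ is *$k$-correct at* $\alpha\in\operatorname{dom}f$ if:

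* **(forth)** $\alpha\in d_{\xi_k}(f^{-1}\{y\})$ for each $y\in R_k(f(\alpha))$;
* **(back)** for $\xi_k$-almost all $\beta<\alpha$, $f(\beta)$ is defined and belongs to $N_k(f(\alpha))$.

We call $f$ *$k$-correct* if this holds throughout its domain.

Correctness at $\alpha$ survives extending $f$. It depends only on $f(\alpha)$ and the restriction of $f$ to any set in $F^{\xi_k}_\alpha$. It is preserved by translations between open intervals of ordinals, since these are homeomorphisms for every $\tau_\xi$. By Lemma 2.1, for $k\ge1$, $e$ normal and $\beta$ a limit,
$$f\text{ is $k$-correct at }e(\beta)\iff f\circ e\text{ is $k$-correct at }\beta. \tag{1}$$

For an uncountable limit cardinal $\theta$ and $x\in W$, consider two statements.

**$\mathrm{Ord}(x,\theta)$.** There are $\gamma<\theta$ and $f:\gamma+1\to W$ such that $f$ is $k$-correct for all $k$, $f(\gamma)=x$, and $f(\alpha)\in R_0^*(x)$ for $\alpha<\gamma$.

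**$\mathrm{Reg}(x,\theta)$.** For every infinite regular $\mu<\theta$ there are a regular $\lambda\in(\mu,\theta)$ and $g:\mathrm{Reg}\cap(\mu,\lambda]\to W$ such that $g$ is $k$-correct for all $k\ge2$, $g(\lambda)=x$, and $g(\alpha)\in R_2^*(x)$ for $\alpha<\lambda$.

**Lemma 2.2.** Suppose $\xi_n<\Lambda$ and $\mathrm{Ord}(x,\theta)$ holds for all frames $(W,R_0,\dots,R_n)$ and all $x\in W$. Then every non-theorem $\varphi$ of $\mathrm{GLP}_\Lambda$ with indices among $\xi_0,\dots,\xi_n$ fails, under some valuation, at an ordinal below $\theta$.

*Proof.* Write $[k]$ for $[\xi_k]$. Beklemishev's logic J, in these $n+1$ modalities, has the GL axioms for each modality and, for $k<l$, the axioms
$$[k]\psi\to[l][k]\psi,\qquad[k]\psi\to[k][l]\psi,\qquad\langle k\rangle\psi\to[l]\langle k\rangle\psi .$$
It is contained in $\mathrm{GLP}_\Lambda$, and it is Kripke complete for the frames defined above [Be1].

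Let $\mathrm{Mon}$ be the conjunction of all $[k]\psi\to[l]\psi$, where $[k]\psi$ is a subformula of $\varphi$ and $k<l\le n$. Since $\mathrm{GLP}_\Lambda$ proves $\mathrm{Mon}$, J does not prove $(\mathrm{Mon}\wedge\bigwedge_k[k]\mathrm{Mon})\to\varphi$. Take a Kripke model refuting this at $x$, and restrict it to $\{x\}\cup R_0^*(x)$. Then $\mathrm{Mon}$ holds everywhere and $\varphi$ fails at $x$.

Take $f$ from $\mathrm{Ord}(x,\theta)$ and pull the valuation back along $f$. We show by induction that a subformula of $\varphi$ holds at $\alpha\le\gamma$ if and only if it holds at $f(\alpha)$. Only the case $[k]\psi$ needs an argument.

If $[k]\psi$ fails at $f(\alpha)$, it fails at $\alpha$ by (forth). If it holds at $f(\alpha)$, it holds at every $y\sim_kf(\alpha)$. By $\mathrm{Mon}$, $\psi$ then holds throughout $N_k(f(\alpha))$, so $[k]\psi$ holds at $\alpha$ by (back). Hence $\varphi$ fails at $\gamma$. ∎

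## 3. From regular cardinals to all ordinals

From now on assume $\square$, which holds in $L$ [Je]. Thus each singular limit ordinal $\alpha$ has a club $C_\alpha\subseteq\alpha$ of order type $c(\alpha)<\alpha$. Each limit point $\beta<\alpha$ of $C_\alpha$ is singular and satisfies $C_\beta=C_\alpha\cap\beta$. Write $C'_\alpha$ for the set of these limit points, and $C_\alpha(\varepsilon)$ for the $\varepsilon$-th element of $C_\alpha$. If $\operatorname{cf}\alpha>\omega$, then $c$ is normal on $C'_\alpha\cup\{\alpha\}$.

**Lemma 3.1.** If $\kappa\in\mathrm{Reg}$, then $\mathrm{Reg}\cap\kappa\in F^2_\kappa$.

*Proof.* By Fodor's lemma, $c$ is constant on a stationary set $S\subseteq\kappa$ of singular limit ordinals. If $\beta$ is singular, then $C'_\beta$ contains at most one point of $S$. So $d_1S\subseteq\mathrm{Reg}$. ∎

Call a map $p$ from a class $U$ of ordinals to the ordinals *locally normal* if, for every $\alpha\in U$:

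* if $\operatorname{cf}\alpha\le\omega$, then $\operatorname{cf}p(\alpha)\le\omega$;
* if $\operatorname{cf}\alpha>\omega$, there is a club $C\subseteq\alpha$ with $C\subseteq U$ such that $p$ is normal on $C\cup\{\alpha\}$.

Such maps preserve uncountable cofinalities. If $p$ and $q$ are locally normal, then so is $q\circ p$ on $p^{-1}(\operatorname{dom}q)$. For $k\ge1$, if $f$ is $k$-correct at $p(\alpha)$, then $f\circ p$ is $k$-correct at $\alpha$. For uncountable cofinality, apply (1) to the enumeration $e$ of $C\cup\{\alpha\}$ and to $p\circ e$. In the other case both filters are improper.

For infinite regular $\lambda$, define $\pi_\lambda:\{\alpha:\operatorname{cf}\alpha\le\lambda\}\to\lambda+1$ recursively by
$$\pi_\lambda(\alpha)=\begin{cases}\alpha&\text{if }\alpha\le\lambda,\\0&\text{if }\alpha>\lambda\text{ is a successor},\\ \pi_\lambda(c(\alpha))&\text{if }\alpha>\lambda\text{ is a limit}.\end{cases}$$
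This map is locally normal, by induction on $\alpha$. If $\alpha>\lambda$ and $D$ is a witnessing club for $c(\alpha)$, then $\{\beta\in C'_\alpha:\beta>\lambda,\ c(\beta)\in D\}$ is one for $\alpha$.

**Lemma 3.2.** Let $\kappa_1,\dots,\kappa_r$ be infinite regular cardinals, not necessarily distinct, with maximum $\mu$. Then $Z=\{\alpha:\operatorname{cf}\alpha\le\mu\}$ has a partition into $U_1,\dots,U_r$, with locally normal maps $p_i:U_i\to\kappa_i+1$, such that each $p_i^{-1}\{\kappa_i\}$ is stationary in every ordinal of cofinality greater than $\mu$.

*Proof.* We first work below $\nu=\mu^+$. For each $\lambda\in\{\kappa_1,\dots,\kappa_r\}$, choose a stationary set $T_\lambda\subseteq(\mu,\nu)$ of ordinals of cofinality $\lambda$ on which $c$ has a constant value $\rho_\lambda$. Since $\operatorname{cf}\rho_\lambda=\lambda$, these values are distinct.

There is $\varepsilon_\lambda<\rho_\lambda$ such that $\alpha\mapsto C_\alpha(\varepsilon_\lambda)$ has infinitely many stationary fibres in $T_\lambda$. Otherwise, by Fodor's lemma, each $\varepsilon<\rho_\lambda$ has a finite set $D_\varepsilon\subseteq\nu$ containing $C_\alpha(\varepsilon)$ for almost all $\alpha\in T_\lambda$. Since $|\rho_\lambda|\le\mu$, the bounded set $\bigcup_\varepsilon D_\varepsilon$ would include $C_\alpha$ for unboundedly many $\alpha<\nu$, which is absurd.

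Choose a normal $e_\lambda:\lambda+1\to\rho_\lambda+1$ with $e_\lambda(\lambda)=\rho_\lambda$ that sends non-limit ordinals to successors. Take $e_\lambda(0)$ above $\varepsilon_\lambda$ and above every $\rho_{\lambda'}<\rho_\lambda$. The ranges $K_\lambda$ are closed and pairwise disjoint.

For the indices $i$ with $\kappa_i=\lambda$, choose distinct values $\delta_i$ with stationary fibres, and put
$$V_i=\{\alpha\in(\mu,\nu)\text{ limit}:c(\alpha)\in K_\lambda,\ C_\alpha(\varepsilon_\lambda)=\delta_i\},\qquad q_i=e_\lambda^{-1}\circ c\restriction V_i .$$
The $V_i$ are disjoint, and $q_i^{-1}\{\kappa_i\}$ is stationary in $\nu$.

If $\alpha\in V_i$, then $c(\alpha)$ is a limit ordinal in $K_\lambda$, hence a limit point of $K_\lambda$. So $\operatorname{cf}q_i(\alpha)=\operatorname{cf}\alpha$. If this cofinality is uncountable, the club $\{\beta\in C'_\alpha:\beta>\mu,\ c(\beta)\in K_\lambda\}$ lies in $V_i$ and witnesses local normality of $q_i$ at $\alpha$.

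Now suppose $\alpha\in(\mu,\nu)\setminus V_i$ has uncountable cofinality. Then either $K_\lambda\cap c(\alpha)$ is bounded in $c(\alpha)$, or $C_\alpha(\varepsilon_\lambda)\ne\delta_i$. In both cases a tail of $C'_\alpha$ avoids $V_i$. Hence $\pi_\mu$ is still locally normal when restricted to $\nu\setminus\bigcup_iV_i$. Add this set to one $V_i$ with $\kappa_i=\mu$, extending $q_i$ by $\pi_\mu$. The $V_i$ now partition $\nu$.

Put $U_i=\pi_\nu^{-1}V_i$ and $p_i=q_i\circ\pi_\nu$. The $U_i$ partition $Z$. If $\operatorname{cf}\alpha=\nu$, then $\pi_\nu$ maps a club of $\alpha$ normally onto a club of $\nu$, so $p_i^{-1}\{\kappa_i\}$ is stationary in $\alpha$. If $\operatorname{cf}\alpha>\nu$, every club of $\alpha$ has a limit point of cofinality $\nu$, and the same conclusion follows. ∎

**Theorem 3.3 (Lifting).** If $\mathrm{Reg}(x,\theta)$ holds for every point $x$ of a frame, then so does $\mathrm{Ord}(x,\theta)$.

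*Proof.* **Step 1.** For each $x$ we find an infinite regular $\kappa_x<\theta$ and a map $f_x:\kappa_x+1\to\{x\}\cup R_1^*(x)$ such that:

* $f_x$ is $k$-correct for all $k\ge1$;
* $f_x(\kappa_x)=x$, and $f_x(\beta)\in R_1^*(x)$ for all limit $\beta<\kappa_x$.

Use induction on $|R_1^*(x)|$. If $R_1^*(x)=\emptyset$, take $\kappa_x=\omega$ and the constant map.

Otherwise list $R_1^*(x)$ as $y_1,\dots,y_r$. Apply Lemma 3.2 to $\kappa_{y_1},\dots,\kappa_{y_r}$, with maximum $\mu$. Take $\lambda$ and $g$ from $\mathrm{Reg}(x,\theta)$ for this $\mu$. Put $\kappa_x=\lambda$ and, for $\alpha\le\lambda$,
$$f_x(\alpha)=\begin{cases}f_{y_i}(p_i(\alpha))&\text{if }\alpha\in U_i,\\ g(\operatorname{cf}\alpha)&\text{if }\operatorname{cf}\alpha>\mu.\end{cases}$$
All values below $\lambda$ lie in $R_1^*(x)$. Correctness on $U_i$ follows from local normality.

Suppose $\operatorname{cf}\alpha=\lambda'>\mu$. Then $f_x(\alpha)\sim_1x$. Every $y_i$ is taken stationarily often below $\alpha$, and $R_1^*(x)\subseteq N_1(f_x(\alpha))$. So $f_x$ is $1$-correct at $\alpha$.

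For $k\ge2$, choose a normal $e:\lambda'+1\to\alpha+1$ with $e(\lambda')=\alpha$. Since $\operatorname{cf}e(\beta)=\beta$ for regular $\beta$, the map $f_x\circ e$ extends $g\restriction(\lambda'+1)$. It is therefore $k$-correct at $\lambda'$, and (1) applies.

**Step 2.** We prove $\mathrm{Ord}(x,\theta)$ by induction on $|R_0^*(x)|$. If $R_0^*(x)=\emptyset$, take $\gamma=0$.

Otherwise, place translates of the maps already obtained for the points of $R_0^*(x)$ one after another. This gives $\delta<\theta$ and a surjection $h:[1,\delta]\to R_0^*(x)$ that is $k$-correct for all $k$. Let $\gamma=\delta\cdot\kappa_x<\theta$. Define $f(0)=h(1)$ and
$$f(\delta\cdot\beta+\varepsilon)=h(\varepsilon)\quad(\beta<\kappa_x,\ 1\le\varepsilon\le\delta),\qquad f(\delta\cdot\beta)=f_x(\beta)\quad(\beta\le\kappa_x\text{ limit}).$$
Then $f(\gamma)=x$, and all earlier values lie in $R_0^*(x)$. The map is correct on each translated block. It is correct at $0$ because $h$ is correct at the isolated point $1$.

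Let $\alpha=\delta\cdot\beta$ with $\beta$ a limit. Then $f(\alpha)\sim_0x$, and every element of $R_0^*(x)$ is taken cofinally often below $\alpha$. So $f$ is $0$-correct at $\alpha$. For $k\ge1$, apply (1) to $e(\beta')=\delta\cdot\beta'$. The maps $f\circ e$ and $f_x$ agree at $\beta$ and on the limit ordinals below $\beta$, which form a set in $F^1_\beta$. ∎

## 4. Completeness from Full Reflection

We recall the definitions of [JW]. For stationary $S,T\subseteq\lambda$, write $S<T$ if almost all points of $T$ lie in $d_1S$. This relation is well-founded. For stationary $S\subseteq\mathrm{Reg}\cap\lambda$, the order $o(S)$ is its rank among such sets. If $S\setminus\mathrm{Reg}$ is stationary, then $o(S)=-1$. *Full Reflection at $\lambda$* says that $S<T$ whenever $T\subseteq\mathrm{Reg}$ and $o(S)<o(T)$.

Put $M_0=\mathrm{Reg}$ and $M_{\eta+1}=d_1M_\eta$, and take intersections at limits. This sequence is decreasing, and the members of $M_\eta$ are the (weakly) *$\eta$-Mahlo* cardinals. Put $E_\eta=M_\eta\setminus M_{\eta+1}$, and let $m(\alpha)=\eta$ for $\alpha\in E_\eta$. By (T2), $d_1E_\eta=M_{\eta+1}$.

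Assume the hypotheses of Theorem A. Then $m(\lambda)<\lambda$ for all $\lambda\in\mathrm{Reg}\cap\theta$, and $M_\gamma$ is unbounded in $\theta$ for all $\gamma<\theta$. Define
$$\sigma_\lambda(A)=\{\eta<m(\lambda):A\cap E_\eta\text{ is stationary in }\lambda\}.$$
The next lemma is essentially Golshani's transfer theorem [Go]. We derive it directly from the axiom.

**Lemma 4.1.** Let $\lambda\in\mathrm{Reg}\cap\theta$, $\rho=m(\lambda)$ and $k<\omega$. Then $F^{k+2}_\lambda$ is generated by the clubs and the sets $\lambda\cap m^{-1}Y$ with $Y\in F^k_\rho$. Consequently
$$\lambda\in d_{k+2}A\iff\rho\in d_k(\sigma_\lambda(A)). \tag{2}$$

*Proof.* The sets $E_\eta\cap\lambda$ for $\eta<\rho$ are stationary, and together they contain almost all regular cardinals below $\lambda$. Since $\rho<\lambda$, the set $A\cap m^{-1}Y$ is stationary in $\lambda$ exactly when $Y$ meets $\sigma_\lambda(A)$. So (2) follows from the first assertion.

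For stationary $S\subseteq\lambda$, let $i(S)=-1$ if $S\setminus\mathrm{Reg}$ is stationary, and let $i(S)=\min\sigma_\lambda(S)$ otherwise. In the second case $S\subseteq M_{i(S)}$ on a club, so $d_1S\subseteq M_{i(S)+1}$ on a club. Thus, for stationary sets of regular cardinals, $S<T$ implies $i(S)<i(T)$. Also $E_\eta\cap\lambda<T$ for every $\eta<i(T)$. By induction, $o(T)=i(T)$.

Full Reflection now gives, for each stationary $S$ and almost all regular $\alpha<\lambda$,
$$\alpha\in d_1S\iff m(\alpha)>i(S). \tag{3}$$
Apply (3) to those sets $A\cap E_\eta$, $\eta<\rho$, that are stationary in $\lambda$. The others are nonstationary in almost all $\alpha$. Intersecting fewer than $\lambda$ clubs, we get
$$\sigma_\alpha(A)=\sigma_\lambda(A)\cap m(\alpha)\quad\text{for almost all regular }\alpha<\lambda. \tag{4}$$

We prove the first assertion by induction on $k$, for all $\lambda$ at once. The filter $F^2_\lambda$ is generated by the clubs and the traces of stationary sets, and it contains $\mathrm{Reg}\cap\lambda$ by Lemma 3.1. So the case $k=0$ follows from (3).

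The filter $F^{k+3}_\lambda$ is generated over $F^{k+2}_\lambda$ by the sets $\lambda\cap d_{k+2}A$ with $\lambda\in d_{k+2}A$. Put $B=\sigma_\lambda(A)$. By (2), the condition on $A$ says that $\rho\in d_kB$. By (2) at smaller cardinals and (4), $d_{k+2}A$ agrees with $m^{-1}(\rho\cap d_kB)$ at almost all regular $\alpha<\lambda$. Every $B\subseteq\rho$ arises in this way, from $A=\lambda\cap m^{-1}B$. So the new generators correspond exactly to those of $F^{k+1}_\rho$. ∎

**Proof of Theorem A.** Take $\xi_k=k$. By induction on odd $n$, we prove $\mathrm{Ord}(x,\theta)$ for all frames $(W,R_0,\dots,R_n)$ and all $x\in W$. By Theorem 3.3 it suffices to prove $\mathrm{Reg}(x,\theta)$. Fix $\mu$.

If $n=1$, take $\lambda=\mu^+$ and $g(\lambda)=x$.

If $n\ge3$, apply the induction hypothesis to the frame $(W,R_2,\dots,R_n)$. We get $\gamma<\theta$ and $f:\gamma+1\to W$, with $f(\gamma)=x$ and all earlier values in $R_2^*(x)$. This map is correct when $R_{k+2}$ is paired with $\tau_k$.

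Let $\lambda$ be the least member of $M_\gamma$ above $\mu$. Then $m(\lambda)=\gamma$, and $m(\alpha)<\gamma$ for regular $\alpha\in(\mu,\lambda)$. Put $g=f\circ m$ on $\mathrm{Reg}\cap(\mu,\lambda]$. For every $k\ge2$, (forth) follows from (2), and (back) follows from the first assertion of Lemma 4.1.

Lemma 2.2 completes the proof. ∎

## 5. Completeness from coherent enumerations

**Definition 5.1.** A *coherent enumeration* assigns to each $\alpha\in\mathrm{Reg}$ an enumeration $\langle X^\alpha_\nu:\nu<\alpha^+\rangle$ of $\mathcal P(\alpha)$, with the following property. Suppose $\kappa\in\mathrm{Reg}$, $\delta<\kappa^+$ and $b:\kappa\to\delta$ is onto. Then for almost all regular $\alpha<\kappa$,
$$X^\alpha_{\bar\nu}=X^\kappa_\nu\cap\alpha\quad\text{for all }\nu\in b[\alpha],$$
where $\nu\mapsto\bar\nu$ is the transitive collapse of $b[\alpha]$.

If $j$ is the ultrapower embedding by a normal measure on $\kappa$, this gives $j(\vec X)^\kappa=\vec X^\kappa$. It is the analogue of the identity $(jP_\kappa)^\kappa=Q_\kappa$ used at the repeat point in [JW, §4].

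**Lemma 5.2.** If $V=L$, there is a coherent enumeration.

*Proof.* List each $\mathcal P(\alpha)$ in $<_L$-increasing order. Given $\kappa,\delta,b$, let $\vec X=\langle X^\kappa_\nu:\nu<\delta\rangle$. For club many $\alpha<\kappa$ there is $H\prec L_{\kappa^+}$ containing $\kappa,\delta,b,\vec X$ with $H\cap\kappa=\alpha$. Then $H\cap\delta=b[\alpha]$.

By condensation, $H$ collapses to a limit level $L_\beta$. This level is an initial segment of $<_L$ and computes that order correctly. So the image of $\vec X$ lists an initial segment of $\mathcal P(\alpha)$. Its $\bar\nu$-th entry is $X^\kappa_\nu\cap\alpha$. ∎

For the rest of this section, assume $\square$ and fix a coherent enumeration.

### When a set becomes null

For $\alpha\in\mathrm{Reg}$ and a set $A$ of ordinals, let $\ell_\alpha(A)$ be the least $\zeta$ with $\alpha\notin d_{\zeta+1}A$. It exists by (T4). By (T1),
$$\alpha\notin d_\xi A\iff\ell_\alpha(A)<\xi\qquad(\xi\ge1). \tag{5}$$

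A *$\zeta$-certificate for $A$ at $\alpha$* is a finite nonempty $s\subseteq\alpha^+$ such that
$$\alpha\in d_\zeta X^\alpha_\nu\ \text{ for all }\nu\in s,\qquad\text{and}\qquad A\cap\alpha\cap\bigcap_{\nu\in s}d_\zeta X^\alpha_\nu=\emptyset .$$
If one exists, then $\ell_\alpha(A)\le\zeta$. For $\zeta=\ell_\alpha(A)$ the filter $F^\zeta_\alpha$ is proper, so a $\zeta$-certificate exists by (T3). Let $t_\alpha(A)$ be the least value of $\max s$ over these certificates. Put
$$r_\alpha(A)=(\ell_\alpha(A),t_\alpha(A)),$$
and order such pairs lexicographically. The pair depends only on $A\cap\alpha$.

Call a filter *normal* if it is closed under diagonal intersections. The improper filter counts as normal.

**Lemma 5.3 (Comparisons persist).** Let $\kappa\in\mathrm{Reg}$, $r_\kappa(A)\le r_\kappa(B)$ and $\zeta=\ell_\kappa(A)$. Suppose $F^{\zeta+1}_\kappa$ is normal. Then for $(\zeta+1)$-almost all $\alpha<\kappa$, if $\alpha\in\mathrm{Reg}$ then $r_\alpha(A)\le r_\alpha(B)$. If the inequality is strict at $\kappa$, the conclusion holds with strict inequality.

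*Proof.* Let $t=t_\kappa(A)$, witnessed by a certificate $s_0$. Fix a surjection $b:\kappa\to t+1$, and write $X_\nu=X^\kappa_\nu$. There is a set in $F^{\zeta+1}_\kappa$ all of whose regular members $\alpha$ satisfy the following.

1. $s_0\subseteq b[\alpha]$, and $X^\alpha_{\bar\nu}=X_\nu\cap\alpha$ for all $\nu\in b[\alpha]$.
2. For all $\nu\in b[\alpha]$, $\alpha\in d_\zeta X_\nu$ if and only if $\kappa\in d_\zeta X_\nu$.
3. For finite $s\subseteq b[\alpha]$, if $B\cap\kappa\cap\bigcap_{\nu\in s}d_\zeta X_\nu$ is nonempty, then it has an element below $\alpha$.
4. $\ell_\alpha(B)\ge\zeta$.

Items 1 and 3 hold on a club. Item 2 follows from (T2) and normality. Item 4 is trivial if $\zeta=0$, and otherwise follows from $\kappa\in d_\zeta B$ and (T2).

Fix such an $\alpha$. The collapse of $s_0$ is a $\zeta$-certificate for $A$ at $\alpha$. Hence $r_\alpha(A)\le(\zeta,\bar t)$.

Suppose $r_\alpha(B)\le(\zeta,\bar t)$. By item 4, $B$ has a $\zeta$-certificate at $\alpha$ with maximum $t_\alpha(B)\le\bar t$. It is the collapse of some $s\subseteq b[\alpha]$. By items 1–3, $s$ is a $\zeta$-certificate for $B$ at $\kappa$. Therefore
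$$(\zeta,t)=r_\kappa(A)\le r_\kappa(B)\le(\zeta,\max s)\le(\zeta,t).$$
So $r_\kappa(A)=r_\kappa(B)$ and $r_\alpha(B)=(\zeta,\bar t)$. Both assertions follow. ∎

In $L$, normality of these filters is known through their connection with indescribability; see [Ba, BW]. The following direct proof adapts the Friedman–Goldfarb–Harrington argument from arithmetic (see [Vi]).

**Lemma 5.4.** $F^{\zeta+1}_\kappa$ is normal for all $\zeta$ and all $\kappa\in\mathrm{Reg}$.

*Proof.* Use induction on $\zeta$, for all $\kappa$ at once. For $\zeta=0$ this is the club filter. Let $\zeta\ge1$, and assume that $F=F^{\zeta+1}_\kappa$ is proper. By Lemma 3.1, $\mathrm{Reg}\cap\kappa\in F$.

Let $Y_i\in F$ for $i<\kappa$. By (T3), allowing repetitions, choose sets $A_i$ for $i<\kappa$ such that $\kappa\in d_\zeta A_i$ and
$$\kappa\cap\bigcap_{j<\omega}d_\zeta A_{\omega\cdot i+j}\subseteq Y_i.$$
Define $B\subseteq\mathrm{Reg}\cap\kappa$ by recursion on $\alpha$:
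$$\alpha\in B\iff r_\alpha(B\cap\alpha)<r_\alpha(A_i)\text{ for all }i<\alpha .$$

*First, $\kappa\in d_\zeta B$.* Otherwise $\eta=\ell_\kappa(B)<\zeta$, so $r_\kappa(B)<r_\kappa(A_i)$ for all $i$. The filter $F^{\eta+1}_\kappa$ is normal by induction. By Lemma 5.3 and a diagonal intersection, it contains a set whose regular members all lie in $B$. It also contains $\kappa\setminus B$. Hence $\kappa\setminus\mathrm{Reg}\in F$, a contradiction.

*Second, if $\beta\in\mathrm{Reg}\cap\kappa\cap d_\zeta B$ and $i<\beta$, then $\beta\in d_\zeta A_i$.* Otherwise $\eta=\ell_\beta(A_i)<\zeta\le\ell_\beta(B)$. By Lemma 5.3 and the induction hypothesis, $(\eta+1)$-almost all $\alpha<\beta$ exceed $i$ and, if regular, satisfy $r_\alpha(A_i)<r_\alpha(B)$. No such $\alpha$ lies in $B$. So $\ell_\beta(B)\le\eta$, a contradiction.

If $i<\beta\in\mathrm{Reg}$, then $\omega\cdot i+j<\beta$ for all $j<\omega$. So the diagonal intersection of the $Y_i$ includes $\mathrm{Reg}\cap\kappa\cap d_\zeta B$, which belongs to $F$. ∎

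Thus the normality assumption in Lemma 5.3 is always satisfied.

### A Solovay function on the regular cardinals

**Proposition 5.5.** Let $n\ge2$, and let $\theta$ be a limit cardinal in which $\mathrm{Reg}\cap d_{\xi_n}^{\,j}(\mathrm{On})$ is unbounded for every $j<\omega$. Then $\mathrm{Reg}(x,\theta)$ holds for every frame $(W,R_0,\dots,R_n)$ and every $x\in W$.

*Proof.* Fix $\mu$ and a linear order of $W$. By recursion on regular $\alpha\in(\mu,\theta)$, we define a finite path $P_\alpha$ starting at $x$. Let $g(\alpha)$ be its last point, and put $S_y=g^{-1}\{y\}$. At stage $\alpha$ the sets $S_y\cap\alpha$ are already known.

A *move from $u$ at $\alpha$* is a pair $(k,y)$ such that
$$2\le k\le n,\qquad uR_ky,\qquad\alpha\notin d_{\xi_k}S_y .$$
Its *level* is $k$. If there is no move from the current point, the path stops. Otherwise choose a move by minimizing first $k$, then $r_\alpha(S_y)$, and then $y$ in the fixed order. Continue from $y$.

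The path has fewer than $|W|$ moves, since $R_2^*$ is a strict partial order. Its levels never decrease: if $(k,y)$ is chosen from $u$, then any move from $y$ of level below $k$ would also have been a move from $u$.

**Claim.** Let $2\le k\le n$, and let $Q$ be the initial part of $P_\alpha$ formed by the moves of level at most $k$. Then for $\xi_k$-almost all $\beta<\alpha$, the path $P_\beta$ is defined, begins with $Q$, and continues only by moves of level at least $k$.

*Proof of the claim.* By Lemma 3.1, (T2) and Lemma 5.3, $\xi_k$-almost all $\beta<\alpha$ are regular, exceed $\mu$, and satisfy the following for all $y,z\in W$.

* (a) For $l<k$, $\beta\in d_{\xi_l}S_y$ if and only if $\alpha\in d_{\xi_l}S_y$.
* (b) If $\alpha\notin d_{\xi_k}S_y$, then $\beta\notin d_{\xi_k}S_y$.
* (c) If $\alpha\notin d_{\xi_k}S_y$ and $r_\alpha(S_y)\le r_\alpha(S_z)$, then $r_\beta(S_y)\le r_\beta(S_z)$. The same holds for strict inequalities.

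For (c), note that $\ell_\alpha(S_y)+1\le\xi_k$ by (5).

Let $(l,y)$ be a move of $Q$, made from $u$. By (a) and (b), it is also a move at $\beta$, and at $\beta$ there is no move from $u$ of lower level.

For every $z\in R_l(u)$ we have $r_\alpha(S_y)\le r_\alpha(S_z)$, strictly if $z$ precedes $y$ in the fixed order. If $(l,z)$ is a move at $\alpha$, this is the selection rule. If it is not, then $\ell_\alpha(S_y)<\xi_l\le\ell_\alpha(S_z)$. By (c), the same move $(l,y)$ is chosen at $\beta$.

From the last point of $Q$ there is no move of level at most $k$ at $\alpha$. By (a), there is none of level below $k$ at $\beta$. Since levels never decrease, the claim follows.

**The value $x$ is attained.** Suppose not. Then every $P_\alpha$ has a last move, so $\alpha\notin d_{\xi_n}S_{g(\alpha)}$. By the claim with $k=n$, the path $P_\beta$ properly extends $P_\alpha$ for $\xi_n$-almost all $\beta<\alpha$. If $\alpha\in d_{\xi_n}^{\,j+1}(\mathrm{On})$, such a $\beta$ can be chosen in $d_{\xi_n}^{\,j}(\mathrm{On})$. Starting from a regular $\alpha\in(\mu,\theta)$ in $d_{\xi_n}^{\,|W|}(\mathrm{On})$, we obtain a path with at least $|W|$ moves. This is impossible.

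Let $\lambda$ be least with $g(\lambda)=x$, and restrict $g$ to $\mathrm{Reg}\cap(\mu,\lambda]$. All earlier values lie in $R_2^*(x)$.

**Correctness.** Condition (forth) holds because there is no move from $g(\alpha)$ at $\alpha$.

For (back), fix $\alpha\le\lambda$ and $k\ge2$. Let $u$ be the last point of the path $Q$ in the claim. The remaining moves of $P_\alpha$ have level above $k$, so $u\sim_kg(\alpha)$. For $\xi_k$-almost all $\beta<\alpha$, the claim gives $g(\beta)\in\{u\}\cup R_k^*(u)$.

Moreover $\alpha\notin d_{\xi_k}S_u$. If $Q$ contains a move, this follows from its last move. Otherwise $u=x$, and $S_x\cap\alpha=\emptyset$ by the choice of $\lambda$. Hence $g(\beta)\in R_k^*(u)\subseteq N_k(g(\alpha))$ for $\xi_k$-almost all $\beta<\alpha$. ∎

**Proof of Theorem B.** If $\Theta\cap d_\xi^{\,j}(\mathrm{On})=\emptyset$, then $[\xi]^j\bot$ is valid on $\Theta$. It is not a theorem of $\mathrm{GLP}_\Lambda$. Indeed, a proof would use finitely many modalities, and renaming them would give a GLP-proof of some $[k]^j\bot$. This is impossible, since GLP is sound for a space in which every topology has infinite rank [BG1, §5].

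Conversely, assume the stated condition, and let $\varphi$ be a non-theorem. Choose $0=\xi_0<1=\xi_1<\dots<\xi_n<\Lambda$, with $n\ge2$, including all its indices. For $j\ge1$ put $\theta_j=\min d_{\xi_n}^{\,j}(\mathrm{On})<\Theta$.

These ordinals strictly increase. By Lemma 2.1 and induction on $j$, a limit ordinal belongs to $d_{\xi_n}^{\,j}(\mathrm{On})$ if and only if its cofinality does. So each $\theta_j$ lies in $\mathrm{Reg}$. The classes $d_{\xi_n}^{\,j}(\mathrm{On})$ decrease with $j$, so $\theta=\sup_j\theta_j\le\Theta$ satisfies the hypothesis of Proposition 5.5. By Theorem 3.3 and Lemma 2.2, $\varphi$ fails at an ordinal below $\theta$.

Finally, $V=L$ implies both combinatorial hypotheses, by [Je] and Lemma 5.2. ∎

**Proof of Corollary C.** By (T2) and induction on $j$, a point that is non-isolated in $\tau_{\xi+1}$ belongs to $d_\xi^{\,j}(\mathrm{On})$ for every $j$. So Bagaria's theorem, quoted in Section 1, and Theorem B give both completeness assertions.

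Conversely, if GLP is complete, then $[n+1]\bot$ is not valid, so $\tau_{n+1}$ has a non-isolated point. For $n\geq1$, the least such point is regular by Lemma 2.1. By Bagaria's theorem it is $\Pi^1_n$-indescribable. ∎

## 6. Remarks

1. The hypotheses of Theorems A and B are incompatible. Under those of Theorem A, take $\lambda<\theta$ with $m(\lambda)=\omega$. By Lemma 4.1, $F^2_\lambda$ is proper but not countably complete, so the conclusion of Lemma 5.4 fails.

2. Completeness does not imply that a weakly compact cardinal exists. In the Jech–Witzany model over a ground model with $\square$, the structure $V_\theta$ satisfies ZFC and the completeness of GLP, and it has no weakly compact cardinal.

3. Indescribability relativizes to $L$. So the completeness of GLP is consistent relative to the existence of a $\Pi^1_n$-indescribable cardinal for every $n$. Corollary C shows that this hypothesis is exact in $L$. I do not claim that it is the exact consistency strength.
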